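# Limit laws for modular symbols and Euclidean algorithms with a fixed denominator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Mazur–Rubin conjectures on the normal distribution and the variance of modular symbols, with no average over the denominator and no condition on it. We also prove, for a single denominator tending to infinity, the central limit theorem for the Euclidean algorithm over ℤ and over four imaginary quadratic rings, the Cauchy law for Dedekind sums, and the limit laws for the sum and the maximum of the partial quotients. The limit laws come from one principle: for an almost additive statistic, a limit law on average over denominators implies the same law along every sequence of denominators.

## 1. Introduction

### 1.1 Previous results

Much is known about a random reduced fraction with denominator *at most* $X$.

- The number of steps of the Euclidean algorithm is asymptotically Gaussian (Hensley [He2]), as are more general costs (Baladi–Vallée [BV]). Kim, Lee and Lim [KLL] extended this to the Euclidean imaginary quadratic fields.
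- Dedekind sums (Vardi [Va]), the largest partial quotient (Hensley [He1]) and the sum of the partial quotients (Bettin–Drappeau [BD]) have limit laws.
- Modular symbols are asymptotically Gaussian (Petridis–Risager [PR], Lee–Sun [LS], and Constantinescu [C] for Bianchi groups). Recently zur Verth [zV] restricted the average to squarefree denominators.

For a *single* denominator $q$, none of these limit laws was known. Mazur and Rubin [MR] conjectured the normal law for modular symbols, together with an asymptotic formula for the variance; see [zV, Conj. 1.1] and [PR, Conj. 1.2]. The variance was computed for prime $q$ in [B+]. For the closely related second moment of twisted $L$-functions to general moduli, see [BP] and its references.

For continued fractions with denominator $q$, the known results include the mean length (Heilbronn, Porter), an upper bound for its variance [By], a law of large numbers [DS], and tail bounds [ABH]. Aistleitner, Borda and Hauke [ABH] ask whether limit laws exist and whether they depend on the arithmetic of $q$. Kim, Lee and Lim [KLL, §8] call the fixed-height problem "extremely difficult in general".

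### 1.2 New results

In Theorems 1–4, $a$ is a uniformly random unit modulo $q$, and $\Rightarrow$ denotes convergence in law as $|q|\to\infty$ through **all** denominators.

**Theorem 1 (Mazur–Rubin conjectures).** Let $L\ge1$ and $0\neq f\in S_2(\Gamma_0(L))$. Put
$$\langle r\rangle=\operatorname{Re}\Big(2\pi i\int_{i\infty}^r f(z)\,dz\Big),\qquad C_f=\frac{16\pi^2}{\operatorname{vol}(\Gamma_0(L)\backslash\mathbb H)}\int_{\Gamma_0(L)\backslash\mathbb H}|f|^2\,dx\,dy .$$

(a) $\langle a/q\rangle/\sqrt{C_f\log q}\Rightarrow\mathcal N(0,1)$.

(b) There are $\delta>0$ and constants $D_{f,d}$, for $d\mid L$, such that $\langle a/q\rangle$ has mean $O(q^{-\delta})$ and variance
$$C_f\log q+D_{f,\gcd(q,L)}+O(q^{-\delta}).$$

Replacing $f$ by $-if$ gives the imaginary part, so both the plus and the minus symbols of an elliptic curve are covered.

**Theorem 2.** Write $a/q=[0;a_1,\dots,a_\ell]$ with $a_\ell\ge2$.

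(a) Let $c:\mathbb N\to\mathbb R_{\ge0}$ be nonzero, with $c(k)=O(\log 2k)$ and $c(k+1)-c(k)=O(1)$. With the constants $\mu(c),\delta(c)>0$ of [BV],
$$\frac{\sum_j c(a_j)-\mu(c)\log q}{\delta(c)\sqrt{\log q}}\Rightarrow\mathcal N(0,1).$$
This covers the number of steps $\ell$, every bounded cost, and the binary length.

(b) The Dedekind sum $\operatorname{Ded}(a/q)$ satisfies $2\pi\operatorname{Ded}(a/q)/\log q\Rightarrow$ the standard Cauchy law.

(c) $(\sum_j a_j)/\log q-\frac{12}{\pi^2}\log\log q\Rightarrow$ the stable law of index 1 found in [BD].

(d) $\mathbb P(\max_j a_j\le t\log q)\to e^{-12/(\pi^2t)}$ for every $t>0$.

This answers the four questions on limit laws in [ABH].

**Theorem 3.** (a) Let $K=\mathbb Q(\sqrt{-d})$ with $d\in\{1,2,3,7\}$, and let $\ell$ be the length of the nearest integer continued fraction. There are $\mu_K,\delta_K>0$, the same as in the averaged law of [KLL], such that
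$$\frac{\ell(a/q)-\mu_K\log|q|}{\delta_K\sqrt{\log|q|}}\Rightarrow\mathcal N(0,1).$$
In particular, $\ell$ is asymptotically Gaussian on the nonempty fixed-height sets $\Sigma_N$ of [KLL].

(b) Let $K$ be imaginary quadratic of class number one. The modular symbols of a weight 2 Bianchi newform $F$ of squarefree level satisfy $\langle a/q\rangle/\sqrt{C_F\log|q|}\Rightarrow\mathcal N(0,1)$, with $C_F$ as in [C].

We now state the general principle. From here on, $K$ is $\mathbb Q$ or an imaginary quadratic field of class number one, and $\mathcal O$ is its ring of integers. For $x=p/k$ and $y=p'/k'$ in $\mathbb P^1(K)$, in lowest terms, put
$$\Delta(x,y)=|pk'-p'k|,\qquad \operatorname{den}x=\Delta(\infty,x).$$
The function $\Delta$ is $\mathrm{SL}_2(\mathcal O)$-invariant, and $\Delta(x,y)=\operatorname{den}x\cdot\operatorname{den}y\cdot|x-y|$ for finite $x,y$. For an integer $L\ge 1$, let $\Gamma\subset \mathrm{SL}_2(\mathcal O)$ be the group of matrices congruent to $\left(\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right)$ modulo $L$.

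Call $S:\mathbb P^1(K)^2\to\mathbb R$ **almost additive** if it vanishes on the diagonal, is $\Gamma$-invariant for some $L$, and there is $C\geq 1$ such that for all distinct $x,z,y$,
$$|S(x,y)-S(x,z)-S(z,y)|\le C(\rho+\rho^{-1})^C,\qquad \rho=\frac{\Delta(x,y)}{\Delta(x,z)\Delta(z,y)}. \tag{A}$$
Write $S(r)=S(\infty,r)$, and let $\mathcal F_X=\{r\in K/\mathcal O:\operatorname{den}r\le X\}$.

**Theorem 4.** Let $S$ be almost additive. Let $s(X)=(\log X)^\gamma$ with $\gamma>0$, and let $m$ satisfy $\sup_{X\le X'\le 2X}|m(X')-m(X)|=o(s(X))$. Suppose that for $r$ uniform in $\mathcal F_X$, the variable $(S(r)-m(X))/s(X)$ converges in law to $\mathcal L$ as $X\to\infty$. Then
$$\frac{S(a/q)-m(|q|)}{s(|q|)}\Rightarrow\mathcal L .$$

We obtain no rate of convergence in the limit laws. We do not treat equidistribution of these statistics in residue classes. In Theorem 3(a) we do not treat $d=11$ or general costs.

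### 1.3 Method and notation

The first half of the continued fraction of $a/q$ is governed by the position of $a/q$. The second half is governed by that of $\bar a/q$, where $a\bar a\equiv1\pmod q$. Expansion in $\mathrm{SL}_2(\mathcal O/q)$ decouples these two positions. This idea comes from work on Zaremba's conjecture by Moshchevitin–Murphy–Shkredov [MMS], Shkredov [Sh] and Zhang [Z].

Section 2 proves the decoupling estimate. Over $\mathbb Z$, an estimate of this type for all moduli is in [Z]. Our proof is different and also works over $\mathcal O$: it reduces to moduli with at most three prime factors. Section 3 shows that the laws of the two halves do not depend on the arithmetic of $q$, and uses the averaged law at a smaller scale to discard the middle. Section 4 gives the applications, and Section 5 computes the variance.

Let $n=[K:\mathbb Q]$, let $K_\infty$ be $\mathbb R$ or $\mathbb C$, and put $\mathrm Nq=|q|^n$. Divisors are taken up to units. We use the standard bounds
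$$\tau(q)=|q|^{o(1)},\qquad \mathrm Nq/\varphi(q)\ll\log\log(3|q|),\qquad |\mathcal F_X|\asymp X^{2n}.$$
Fix a $\mathbb Z$-basis $(\omega_i)$ of $\mathcal O$, and give $\mathcal D=\sum_i[0,1)\omega_i$ measure 1. For an integer $H\geq 1$ put $\mathcal B_H=\mathcal O\cap H\mathcal D$. The lattice $d\mathcal O$ is similar to $\mathcal O$. Hence, for $h$ uniform in $\mathcal B_H$, counting lattice points gives
$$\mathbb P(h\equiv r \bmod d)=1/\mathrm Nd+O(1/H) \tag{1}$$
uniformly in $d\ne0$ and $r$. Finally, $u(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$, and $u^-(x)$ is its transpose.

## 2. Decoupling $a$ from its inverse

**Theorem 5.** Fix $K$, $L$ and $\varepsilon>0$. There is $\kappa>0$ with the following property. Let $H\ge|q|^\varepsilon$, and let $F,F':\mathcal O/q\to\mathbb C$ be bounded by 1. Let $a\in(\mathcal O/q)^\times$ and $h,h'\in\mathcal B_H$ be uniform and independent. Then
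$$\mathbb E\,F(a+h)F'(\bar a+Lh')=\Big(\frac1{\mathrm Nq}\sum_{x\bmod q}F(x)\Big)\,\mathbb E\,F'(\bar a+Lh')+O(|q|^{-\kappa}).$$

We follow the scheme of Bourgain–Gamburd [BG] and use two published results.

**Product theorem** ([PS]; see also [Hel], [BGT]). There is an absolute $c>0$ such that, if $\mathbb F$ is a finite field with $|\mathbb F|\ge4$ and $A$ generates $\mathrm{PSL}_2(\mathbb F)$, then $A^3=\mathrm{PSL}_2(\mathbb F)$ or $|A^3|\ge c|A|^{1+c}$.

**Weighted Balog–Szemerédi–Gowers theorem** (see [T]). Let $\nu$ be a symmetric probability measure on a finite group, with $\|\nu*\nu\|_2\ge\|\nu\|_2/M$ for some $M\ge2$. Then there are a symmetric set $A\ni1$ and an element $g$ such that $A^2$ is covered by $M^{O(1)}$ left translates of $A$, and
$$|A|\le M^{O(1)}\|\nu\|_2^{-2},\qquad \nu(gA)\ge M^{-O(1)}.$$

### 2.1 Setup

In §§2.1–2.3, $Q$ is large and $H\ge Q^\varepsilon$, with $0<\varepsilon<1$. Let $\alpha$ and $\beta$ be the laws of $u(-h)$ and $u^-(-Lh)$. Put $\mu=\check\alpha*\beta*\check\beta*\alpha$, where the check denotes inversion. Then $\mu$ is symmetric. It is the law of $u(x)u^-(y)u(z)$, where $x=h_1$, $y=L(h_2-h_3)$, $z=-h_4$, and the $h_i$ are independent and uniform in $\mathcal B_H$. For every unitary representation $\pi$,
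$$\|\pi(\mu)\|=\|\pi(\beta)^*\pi(\alpha)\|^2 .$$

Put $G_d=\mathrm{SL}_2(\mathcal O/d)$. An irreducible representation of $G_d$ has *level* $e$ if $e$ is the least divisor of $d$ for which it factors through $G_e$.

Such a representation has dimension at least $(\mathrm Ne)^{1-o(1)}$. To see this, first let $e=p^j$. The conjugates of $u(p^{j-1}\mathcal O)$ generate the kernel of $G_{p^j}\to G_{p^{j-1}}$. So the restriction to $u(\mathcal O)$ contains a primitive additive character $\psi$. It then contains $\psi(t^2\,\cdot)$ for every unit $t$, and these are $\gg\mathrm Np^j$ distinct characters. The general case follows by taking tensor products.

Let $\lambda(e)$ be the maximum of $\|\pi(\mu)\|$ over irreducible $\pi$ of level $e$. Put
$$\Phi_k(d)=|G_d|\sum_{g\in G_d}\mu^{*k}(g)^2=\sum_{\pi\in \widehat{G_d}}\dim\pi\cdot\operatorname{tr}\pi(\mu)^{2k}.$$
This is nonincreasing in $k$ and lies in $[1,(\mathrm Nd)^3]$. The second expression gives
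$$(\mathrm Ne)^{1-o(1)}\lambda(e)^{2k}\le\Phi_k(e),\qquad \Phi_k(d)\le\sum_{e\mid d}(\mathrm Ne)^3\lambda(e)^{2k}. \tag{2}$$
This use of multiplicities goes back to Sarnak–Xue [SX]. The first expression gives
$$\Phi_k(e)\le \mathrm N(e/e_1)^3\,\Phi_k(e_1)\qquad(e_1\mid e), \tag{3}$$
because pushing a measure forward cannot decrease the sum of the squares of its masses.

### 2.2 At most three large primes

**Lemma 6.** For every $\eta>0$ there is $k=k(\varepsilon,\eta)$ such that, for large $Q$, we have $\Phi_k(d)\le Q^\eta$ whenever $\mathrm Nd\le Q$ and $d$ is a product of at most three primes, not necessarily distinct, each of norm at least $Q^\eta$.

*Proof.* Put $\theta=\min(\varepsilon,\eta/2)$. The residue characteristics of $d$ are at least $Q^\theta$, which we may assume exceeds $L+3$. We claim that for every proper subgroup $M<G_d$, every $g$ and every $k\ge1$,
$$\mu^{*k}(gM)\le 2Q^{-\theta}. \tag{4}$$

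Let $J$ be a proper additive subgroup of $\mathcal O/d$. For some $i$, both $\omega_i$ and $L\omega_i$ have order at least $Q^\theta$ modulo $J$. So each of $y$ and $z$ lies in a given coset of $J$ with probability at most $Q^{-\theta}+1/H$.

Now consider the last factor $u(x)u^-(y)u(z)$ of the random product. If $M\not\supseteq u(\mathcal O)$, condition on all variables except $z$. Membership in $gM$ then confines $z$ to a coset of a proper subgroup. If $M\supseteq u(\mathcal O)$, then $z$ is irrelevant. In that case $M\not\supseteq u^-(\mathcal O)$, since the two subgroups generate $G_d$, and the same argument applies to $y$. This proves (4).

Let $\delta>0$ be small in terms of $\theta$. Since $1\le\Phi_k(d)\le Q^3$, some $k=2^j$ with $j\le3/\delta$ satisfies $\Phi_{2k}(d)\ge Q^{-\delta}\Phi_k(d)$. Apply the Balog–Szemerédi–Gowers theorem to $\nu=\mu^{*k}$ on $G_d$, obtaining a set $A$. By (4), $A$ generates $G_d$.

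For a prime $p\mid d$, let $A_p$ be the image of $A$ in $\mathrm{PSL}_2(\mathcal O/p)$. Applying (4) to the kernel gives $|A_p|\ge Q^{\theta-O(\delta)}$. Also $|A_p^3|\le Q^{O(\delta)}|A_p|$. The product theorem therefore gives
$$A_p^3=\mathrm{PSL}_2(\mathcal O/p). \tag{5}$$

We next lift this, in the spirit of [BoV]. Write $d=p_1\cdots p_t$ and $d_i=p_1\cdots p_i$. Let $\bar G_i=\prod_{p^j\| d_i}(G_{p^j}/\pm1)$. We show that $A^{m_i}$ maps onto $\bar G_i$ for absolute constants $m_i$. By (5) we may take $m_1=3$.

Put $\mathbb F=\mathcal O/p_{i+1}$. The kernel $N$ of $\bar G_{i+1}\to\bar G_i$ is either $\mathrm{PSL}_2(\mathbb F)$ or the additive group $\mathfrak{sl}_2(\mathbb F)$. In both cases conjugation acts on $N$ through $\mathrm{PSL}_2(\mathbb F)$. Work in $\bar G_{i+1}$. By Schreier's lemma, $A^{2m_i+1}\cap N$ generates $N$, so it contains a nontrivial element $w$. By (5), $A^{2m_i+7}$ contains all conjugates of $w^{\pm1}$. It remains to see that boundedly many of these suffice to express every element of $N$.

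- If $N$ is simple, the conjugacy class generates $N$ and has at least $|N|^{1/3}$ elements. Apply the product theorem a bounded number of times.
- If $N=\mathfrak{sl}_2(\mathbb F)$, conjugate so that the lower left entry $c$ of $w$ is nonzero. With $w_x=u(x)wu(-x)$,
$$w_{x+1}-w_x-w_1+w_0=\begin{pmatrix}0&-2cx\\0&0\end{pmatrix}.$$
These elements fill a line, and three conjugates of that line span $N$.

Hence
$$|G_d|/8\le|A^{m_t}|\le Q^{O(\delta)}|A|\le Q^{O(\delta)}\|\nu\|_2^{-2}.$$
That is, $\Phi_k(d)\le Q^{O(\delta)}\le Q^\eta$. By monotonicity, one value of $k$ works for all $d$. ∎

### 2.3 All moduli

**Proposition 7.** For every $\eta>0$ there is $\kappa>0$ such that, for large $Q$, we have $\lambda(d)\le Q^{-\kappa}$ whenever $Q^\eta\le\mathrm Nd\le Q$.

*Proof.* Let $\mathsf P(\theta)$ be the following statement: for every $\eta>0$ there is $k$ such that, for large $Q$, $\Phi_k(d)\le Q^\eta$ whenever $\mathrm Nd\le Q^\theta$. By (2), it suffices to prove $\mathsf P(1)$.

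We first prove $\mathsf P(\varepsilon)$. If $\mathrm Nd\le H$, then by (1) each value of $(x,y,z)$ modulo $d$ has probability $\ll(\mathrm Nd)^{-3}$. The matrix $u(x)u^-(y)u(z)$ has first column $(1+xy,\,y)$. So it determines $y$, leaves at most $\mathrm N\gcd(y,d)$ choices for $x$, and then determines $z$. Therefore
$$\Phi_1(d)\ll\frac1{\mathrm Nd}\sum_{y\bmod d}\mathrm N\gcd(y,d)\le\tau(d).$$

We now show that $\mathsf P(\theta)$ implies $\mathsf P(\theta')$, where $\theta'=\min(1,\theta/0.85)$. Fix $\eta$, and let $e$ have norm $E\in[Q^{\eta/4},Q^{\theta'}]$. We choose $e_1\mid e$ with $\mathrm N(e/e_1)\le E^{0.3}$ as follows.

- If $e$ has a divisor with norm in $[E^{0.15},E^{0.3}]$, let $e_1$ be the complementary divisor. Then $\mathrm Ne_1\le Q^\theta$.
- Otherwise every prime factor of $e$ has norm below $E^{0.15}$ or above $E^{0.3}$. Multiplying the small ones together one at a time, with multiplicity, shows that their product has norm below $E^{0.15}$. Let $e_1$ be the product of the large ones. There are at most three.

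By $\mathsf P(\theta)$ or Lemma 6, there is $k$, independent of $e$ and $Q$, with $\Phi_k(e_1)\le Q^{\eta/400}\le E^{0.01}$. By (3), $\Phi_k(e)\le E^{0.91}$. By (2), $\lambda(e)^{2k}\le E^{-0.08}$. Using (2) again, for $\mathrm Nd\le Q^{\theta'}$,
$$\Phi_{40k}(d)\le\tau(d)Q^{3\eta/4}\le Q^\eta .$$
Finitely many such steps give $\mathsf P(1)$. ∎

### 2.4 Proof of Theorem 5

Subtracting a constant, assume that $F$ has mean zero and $|F|\le2$. Put $Q=\mathrm Nq$, so that $H\ge Q^{\varepsilon/2}$. Let $\pi$ be the permutation representation of $G_q$ on $\ell^2(\mathbb P^1(\mathcal O/q))$.

Regard $F$ as a function on the chart $\{[x:1]\}$ and $F'$ as a function on the chart $\{[1:x]\}$, both extended by zero. The charts meet in the points $[a:1]=[1:\bar a]$. So the expectation in the theorem equals
$$\varphi(q)^{-1}\big\langle\pi(\alpha)F,\pi(\beta)\overline{F'}\big\rangle .$$

Decompose $\pi$ by level and take $\eta=\varepsilon/4$. By Proposition 7, the levels $d$ with $\mathrm Nd\ge Q^\eta$ together contribute $O(Q^{1-\kappa/2})$ to the inner product.

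Vectors of level $d$ are constant on the fibres of $\mathbb P^1(\mathcal O/q)\to\mathbb P^1(\mathcal O/d)$. These fibres have size at least $Q/\mathrm Nd$, and only $\mathrm Nd$ of them meet the first chart. By (1), the sum of $\pi(\alpha)F$ over the fibre above $[r:1]$ is
$$\sum_{x\bmod q}F(x)\,\mathbb P(h\equiv x-r\bmod d)\ll Q/H .$$
So the level $d$ component of $\pi(\alpha)F$ has norm $\ll Q^{1/2}\,\mathrm Nd/H$. The levels with $\mathrm Nd<Q^\eta$ therefore contribute $O(\tau(q)Q^{1-\varepsilon/4})$. Dividing by $\varphi(q)=Q^{1-o(1)}$ completes the proof. ∎

## 3. Proof of Theorem 4

For $\sigma\in\mathrm{SL}_2(\mathcal O)$ put $S^\sigma(x,y)=S(\sigma x,\sigma y)$. This function depends only on the bottom row of $\sigma$ modulo $L$. It satisfies (A) and is invariant under translation by $L\mathcal O$.

### 3.1 Approximants

By Dirichlet's theorem, for $x\in K_\infty$ and $T\ge1$ there is $r=r_T(x)\in K$ with
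$$\operatorname{den}r\le T,\qquad|x-r|\le C_0/(T\operatorname{den}r).$$
Choose it measurably, with $r_T(x+k)=r_T(x)+k$ for $k\in\mathcal O$. Call $r\in K$ a **$(T,R)$-approximant** of $x$ if both $(\operatorname{den}r)/T$ and $T^2|x-r|$ lie in $[1/R,R]$. It is then a $(T,2R)$-approximant of every point within $1/(2RT^2)$ of $x$.

**Lemma 8.** Let $R\ge2$.

(i) $r_T(x)$ is a $(T,R)$-approximant of $x$ outside a subset of $K_\infty/\mathcal O$ of measure $O(1/R)$.

(ii) $S(x,y)\ll\Delta(x,y)^{C}$.

(iii) If $r,r'$ are $(T,R)$-approximants of the same point, then $S^\sigma(\infty,r)-S^\sigma(\infty,r')$ and $S^\sigma(r,\infty)-S^\sigma(r',\infty)$ have size at most $R^{O(1)}$.

*Proof.* (i) The set where $\operatorname{den}r_T(x)<C_0T/R$ has measure
$$\ll\sum_{0<|k|<C_0T/R}|k|^n(T|k|)^{-n}\ll R^{-n}.$$
Off this set, $|x-r_T(x)|\le R/T^2$. The set where $|x-r_T(x)|<1/(RT^2)$ has measure $\ll T^{2n}(RT^2)^{-n}=R^{-n}$.

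(ii) Let $M(D)$ be the maximum of $|S(x,y)|$ over pairs with $\Delta(x,y)\le D$. It is finite, since these pairs form finitely many $\Gamma$-orbits. Let $\operatorname{den}y=D'\in(1,D]$ and $z=r_{\sqrt{D'}}(y)$. Then $\Delta(\infty,z)\le\sqrt{D'}$ and $1\le\Delta(z,y)\le C_0\sqrt{D'}$. Applying (A) to $S^\sigma$ and $(\infty,z,y)$ gives $M(D)\le2M(C_0\sqrt D)+O(D^C)$, which implies (ii).

(iii) If $r\ne r'$, then $1\le\Delta(r,r')\le2R^3$. Apply (A) to $(\infty,r,r')$ and $(r',r,\infty)$, and use (ii). ∎

Define
$$A_T(x)=S(\infty,r_T(x)),\qquad B^\sigma_T(x)=S^\sigma(r_T(x),\infty),\qquad B_T=B_T^{1}.$$
Then $A_T$ is $\mathcal O$-periodic, and
$$B_T^\sigma(x+k)=B_T^{\sigma u(k)}(x)\qquad(k\in\mathcal O). \tag{6}$$

Fix $0<\varepsilon<1/4$, let $X\to\infty$, and set
$$R=\big\lceil e^{\sqrt{\log\log X}}\big\rceil,\qquad T_1=X^{1/2-\varepsilon},\qquad T_2=X^{1/2}R^{-2},\qquad Z=T_2/T_1 .$$
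Note that $R^{O(1)}=o(s(X))$ and $s(Z)\le\varepsilon^\gamma s(X)$. Fix also a Lipschitz function $\chi_0:\mathbb R\to\mathbb C$ bounded by 1, and put $\chi(t)=\chi_0(t/s(X))$.

### 3.2 Three lemmas

The first lemma controls the middle of the expansion.

**Lemma 9.** For every $\eta>0$ there is $\Lambda$, independent of $\varepsilon$, with the following property. For large $X$ and all $x\in K_\infty/\mathcal O$ outside a set of measure $\eta$, the increments
$$A_{T_2}(x)-A_{T_1}(x)\quad\text{and}\quad B^\sigma_{T_2}(x)-B^\sigma_{T_1}(x)\quad(\text{for all }\sigma)$$
lie within $\Lambda s(Z)$ of $m(Z)$.

*Proof.* By Lemma 8(i), there is $R_0=R_0(\eta)$ such that, outside a set of measure $\eta/2$, the point $r_i=r_{T_i}(x)$ is a $(T_i,R_0)$-approximant of $x$ for $i=1,2$. We consider only such $x\in\mathcal D$. Implied constants may depend on $R_0$.

For large $X$ we have $|r_1-r_2|\asymp T_1^{-2}$. Hence $Z/C_1\le\Delta(r_1,r_2)\le C_1Z$, with $C_1=C_1(R_0)$. By (A), the increments are $S(r_1,r_2)+O(1)$ and $S^\sigma(r_2,r_1)+O(1)$.

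Call an $\mathrm{SL}_2(\mathcal O)$-orbit of unordered pairs *bad* if it has $\Delta\in[Z/C_1,C_1Z]$ and contains a pair which, in some order, satisfies
$$|S(y,y')-m(Z)|>\tfrac12\Lambda s(Z).$$
It suffices to show that $\{r_1,r_2\}$ rarely lies in a bad orbit.

*Counting bad orbits.* Choose finitely many representatives $\sigma$ for $\Gamma\backslash\mathrm{SL}_2(\mathcal O)$, none of which fixes $\infty$. Moving the offending pair by $\Gamma$, we may write it as $(\sigma\infty,\sigma r)$. Translating $r$ by $L\mathcal O$, we may assume $1\le|r-\sigma^{-1}\infty|\ll1$.

Then $r'=\sigma r$ lies in a fixed bounded set, and $\operatorname{den}r'\le C_2Z$ with $C_2=C_2(R_0)$. The triple $(\infty,\sigma\infty,r')$ has $\rho=|r-\sigma^{-1}\infty|\asymp1$. So $S(r')=S(\sigma\infty,r')+O(1)$, and for large $X$,
$$|S(r')-m(C_2Z)|>\tfrac14\Lambda s(C_2Z).$$
The pair $(\sigma,r')$ determines the orbit. By the assumed limit law on $\mathcal F_{C_2Z}$, there are at most $\delta(\Lambda)Z^{2n}$ bad orbits for large $Z$, where $\delta(\Lambda)\to0$ as $\Lambda\to\infty$.

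*Counting pairs $(r_1,r_2)$.* There are $O(T_1^{2n})$ possibilities for $r_1$. Fix one and write $r_1=g\infty$. Then
$$|g^{-1}r_2-g^{-1}\infty|=(\operatorname{den}r_1)^{-2}|r_1-r_2|^{-1}\ll1 .$$
An orbit contains $\{\infty,r\}$ for only $O(1)$ classes $r$ modulo $\mathcal O$. So each bad orbit gives $O(1)$ choices of $r_2$. Each choice confines $x$ to a set of measure $O(T_2^{-2n})$. The total measure is
$$\ll T_1^{2n}\,\delta(\Lambda)Z^{2n}\,T_2^{-2n}=\delta(\Lambda),$$
which is below $\eta/2$ for large $\Lambda$. ∎

The second lemma removes the dependence on $\sigma$. It is a version of Eagleson's argument on change of measure in limit theorems.

**Lemma 10.** For every $\sigma$, $\displaystyle\int_{\mathcal D}\chi(B^\sigma_{T_1})\,dx=\int_{\mathcal D}\chi(B_{T_1})\,dx+o(1)$.

*Proof.* Let $x$ range over a compact subset of $K_\infty\setminus\{\sigma^{-1}\infty\}$. If $r$ is a $(T_1,R)$-approximant of $x$, then $\sigma r$ is a $(T_1,O(R))$-approximant of $\sigma x$. Moreover $S(\sigma r,\sigma\infty)=S(\sigma r,\infty)+O(1)$. This is trivial if $\sigma\infty=\infty$. Otherwise it follows from (A) for $(\sigma r,\infty,\sigma\infty)$, where $\rho\asymp1$. By Lemma 8,
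$$\chi(B^\sigma_{T_1})-\chi(B_{T_1})\circ\sigma\to0\quad\text{locally in measure}.$$

Suppose that $\chi(B_{T_1})\to\psi$ weak-$*$ in $L^\infty(K_\infty)$ along a sequence $X\to\infty$. Then $\chi(B^\sigma_{T_1})\to\psi\circ\sigma$. For $\sigma\in\Gamma$ we have $B^\sigma_{T_1}=B_{T_1}$, so $\psi$ is $\Gamma$-invariant. A lattice in $\mathrm{SL}_2(K_\infty)$ acts ergodically on $\mathbb P^1(K_\infty)$, by Moore's theorem. So $\psi$ is constant, and the two integrals have the same limit. Weak-$*$ compactness finishes the proof. ∎

The third lemma removes the coprimality condition.

**Lemma 11.** Let $|q|\le X$ and let $H\ge R$ be an integer. Let $a\in(\mathcal O/q)^\times$ and $w\in H\mathcal D$ be uniform and independent. Then the law of $(a+w)/q$ on $K_\infty/\mathcal O$ is within $o(1)$ of Lebesgue measure in total variation, uniformly in $q$ and $H$.

*Proof.* Let $W$ be $\mathrm Nq/\varphi(q)$ times the indicator function of the units modulo $q$. On the tile $(x+\mathcal D)/q$, the density in question is $\mathbb E\,W(x-h)$, with $h$ uniform in $\mathcal B_H$.

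The Fourier coefficient of $W$ at an additive character of conductor $d$ has modulus $1/\varphi(d)$ if $d$ is squarefree, and vanishes otherwise. If $h'$ is an independent copy of $h$, then by (1),
$$\sum_{\psi\bmod d,\ \psi\ne1}|\mathbb E\psi(h)|^2=\mathrm Nd\cdot\mathbb P(h\equiv h'\bmod d)-1\ll\mathrm Nd/H .$$
By Parseval, the squared $L^2$ distance between the density and 1 is
$$\ll\frac1H\prod_{p\mid q}\Big(1+\frac{\mathrm Np}{(\mathrm Np-1)^2}\Big)\ll\frac{\log\log X}{R}=o(1).\qquad∎$$

### 3.3 Conclusion of the proof

All estimates below are uniform in $X/R\le|q|\le X$. Given the random unit $a$, choose
$$g=\begin{pmatrix}a&*\\q&b\end{pmatrix}\in\mathrm{SL}_2(\mathcal O),\qquad\text{so that}\quad g\infty=a/q,\quad g^{-1}\infty=-b/q,\quad b\equiv\bar a .$$
Put
$$\mathsf A_T(w)=A_T\big((a+w)/q\big),\qquad \mathsf B_T(w)=B^g_T\big(-(b+w)/q\big).$$
By (6), these do not depend on the representatives $a$ and $b$.

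Let $H=\lceil X^\varepsilon\rceil$. Let $w_0,w_1,w_2$ be uniform in $R\mathcal D$, $H\mathcal D$ and $LH\mathcal D$ respectively, and independent of each other and of $a$. Lemma 11 applies to each of the points $(a+w_i)/q$ and $-(b+w_i)/q$.

**Step 1: splitting in half.** We have $|w_0/q|\ll R^{-2}T_2^{-2}$. Put $r=r_{T_2}((a+w_0)/q)$ and $r'=r_{T_2}(-(b+w_0)/q)$. With probability $1-o(1)$, these are $(T_2,2R)$-approximants of $a/q$ and $-b/q$ respectively. In that case
$$\operatorname{den}(gr')=\Delta(-b/q,r')\qquad\text{and}\qquad\Delta(gr',a/q)=\operatorname{den}r'$$
are both within a factor $R^{O(1)}$ of $X^{1/2}$. So $gr'$ is a $(T_2,R^{O(1)})$-approximant of $a/q$. Apply (A) to $(\infty,gr',a/q)$, and Lemma 8(iii) to $r$ and $gr'$. This gives
$$S(a/q)=\mathsf A_{T_2}(w_0)+\mathsf B_{T_2}(w_0)+O(R^{O(1)}).$$

**Step 2: removing the middle.** By Lemma 9, we may replace $T_2$ by $T_1$ and add $2m(Z)$. The error is at most $2\Lambda s(Z)$, outside an event of probability $2\eta+o(1)$.

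Next, $|(w_i-w_0)/q|\ll RX^{-\varepsilon}T_1^{-2}$. By Lemma 8, with probability $1-o(1)$, replacing $w_0$ by $w_1$ in $\mathsf A_{T_1}$ and by $w_2$ in $\mathsf B_{T_1}$ costs at most $R^{O(1)}$. Write $\mathsf A=\mathsf A_{T_1}(w_1)$ and $\mathsf B=\mathsf B_{T_1}(w_2)$. We have shown that
$$\mathbb P\Big(|S(a/q)-\mathsf A-\mathsf B-2m(Z)|>3\Lambda\varepsilon^\gamma s(X)\Big)\le2\eta+o(1). \tag{7}$$

**Step 3: decoupling.** For $x\in\mathcal O$, let $[q,x]$ denote any matrix in $\mathrm{SL}_2(\mathcal O)$ with bottom row congruent to $(q,x)$ modulo $L$. Define
$$F(x)=\int_{\mathcal D}\chi\Big(A_{T_1}\Big(\frac{x+y}q\Big)\Big)dy,\qquad F'(x)=\int_{\mathcal D}\chi\Big(B^{[q,x]}_{T_1}\Big(-\frac{x+Ly}q\Big)\Big)dy,$$
with $F'(x)=0$ if no such matrix exists. Both are functions modulo $q$, by (6). The mean of $F$ is $\int_{\mathcal D}\chi(A_{T_1})$. Since $B^{[q,b+Lh']}_{T_1}=B^g_{T_1}$, Theorem 5 gives
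$$\mathbb E\,\chi(\mathsf A)\chi(\mathsf B)=\Big(\int_{\mathcal D}\chi(A_{T_1})\Big)\,\mathbb E\,\chi(\mathsf B)+o(1).$$

**Step 4: the law of the second half.** Take $b$ uniform among the classes modulo $Lq$ that are prime to $q$, and condition on $b\equiv j\pmod L$. This fixes the $L\mathcal O$-periodic function $B^g_{T_1}$.

The conditional density of $-(b+w_2)/q$ at a point $x\in K_\infty/L\mathcal O$ is proportional to the number of $b\equiv j\pmod L$, prime to $q$, in $-qx-LH\mathcal D$. By Möbius inversion and (1), this number is
$$H^n\Big(\prod_{p\mid q,\ p\nmid L}\big(1-1/\mathrm Np\big)+O(\tau(q)/H)\Big).$$
So the density is asymptotically constant. By Lemma 10 and (6),
$$\mathbb E\,\chi(\mathsf A)\chi(\mathsf B)=\int_{\mathcal D}\chi(A_{T_1})\cdot\int_{\mathcal D}\chi(B_{T_1})+o(1). \tag{8}$$
The main term does not depend on $q$.

**Step 5: comparing denominators.** Take $\chi_0(t)=e^{i\xi t}$, and write $\phi_q=\mathbb E\,\chi(S(a/q))$. By (7) and (8),
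$$\limsup_{X\to\infty}\ \sup_{X/R\le|q|,|q'|\le X}|\phi_q-\phi_{q'}|\ll\eta+|\xi|\Lambda\varepsilon^\gamma .$$
The left side depends on neither $\varepsilon$ nor $\eta$. Letting $\varepsilon\to0$ and then $\eta\to0$ shows that it is zero.

Fractions with denominator below $X/R$ form a proportion $o(1)$ of $\mathcal F_X$. So $\phi_q$ differs by $o(1)$ from the average of $\chi(S(r))$ over $\mathcal F_X$. Take $X=|q|$ and apply Lévy's continuity theorem. ∎

## 4. Applications

Each of Theorems 1(a), 2 and 3 is known when $a/q$ is replaced by a uniform element of $\mathcal F_X$ and $|q|$ by $X$. These averaged statements are our inputs:

| Statement | 1(a) | 2(a) | 2(b) | 2(c) | 2(d) | 3(a) | 3(b) |
|---|---|---|---|---|---|---|---|
| Averaged version | [PR] | [BV] | [Va] | [BD] | [He1] | [KLL] | [C] |

Some sources normalise by $\operatorname{den}r$ instead of $X$. This is equivalent, because $\log(X/\operatorname{den}r)$ is tight. In each case $m(X)$ is a constant multiple of $\log X$ or of $\log X\log\log X$, so the condition on $m$ holds. It remains to check almost additivity.

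### 4.1 Modular symbols: Theorems 1(a) and 3(b)

The integral of a closed, invariant, cuspidal 1-form from $x$ to $y$ is exactly additive, so Theorem 4 applies.

For arbitrary level $L$, the averaged law is [PR, Thm. 1.11]. It gives the normal law, with the same constant $C_f$, on the rationals equivalent to any given cusp, ordered by a constant multiple of the denominator. We sum over the finitely many cusps. ∎

### 4.2 Sums over partial quotients: Theorem 2(a), (c)

Let $c$ have bounded increments; this includes $c(k)=k$. Set $c(0)=c(-1)=0$. For a cusp $v=g\infty$ with $g\in\mathrm{SL}_2(\mathbb Z)$, write $x_v=g^{-1}x$. Let $n_v(x,y)$ be the number of integers strictly between $x_v$ and $y_v$. This is the number of Farey edges with endpoint $v$ crossed by the geodesic from $x$ to $y$. Define the $\mathrm{SL}_2(\mathbb Z)$-invariant function
$$S(x,y)=\sum_{v\ne x,y}c\big(n_v(x,y)-1\big).$$

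Let $r=[0;a_1,\dots,a_\ell]$ have convergents $p_j/q_j$. The geodesic from $\infty$ to $r$ crosses $a_j+1$ edges at $p_{j-1}/q_{j-1}$ for $1<j<\ell$, and $a_j+O(1)$ edges there for $j=1,\ell$. It crosses at most one edge at any other cusp. This is the classical description of continued fractions by the Farey tessellation. Hence $S(r)=\sum_jc(a_j)+O(1)$.

To check (A), take $z=\infty$, so that $\rho=|x-y|$. For $v$ of denominator $k$ we have
$$|x_v-\infty_v|=k^{-2}|x-v|^{-1}.$$
The terms with $v\in\{x,y,\infty\}$ contribute $O(\rho+\rho^{-1})$. For any other $v$ we have $n_v(x,y)=|x_v-y_v|+O(1)$, and likewise for the other two pairs. Since $c$ has bounded increments, the contribution of $v$ to the left side of (A) is
$$\ll1+\min\big(|x_v-\infty_v|,|y_v-\infty_v|\big)\le1+2/\rho . \tag{9}$$

Few cusps $v$ contribute.

- Suppose $k\ge2$. Then $\infty_v$ is at distance at least $1/k$ from $\mathbb Z$. If $|x-v|>1/k$, then $x_v$ and $\infty_v$ lie in the same component of $\mathbb R\setminus\mathbb Z$, and the contribution vanishes. The same holds for $y$. This leaves $k\le2/\rho$, with at most three $v$ for each $k$.
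- Suppose $k=1$. If $v$ is at distance more than 1 from both $x$ and $y$, then all three counts $n_v$ are at most 1, and the contribution vanishes.

The total is $O(\rho+\rho^{-2})$, which proves (A). ∎

### 4.3 The largest partial quotient: Theorem 2(d)

Put $S(x,y)=\max_{v\ne x,y}n_v(x,y)$, so that $S(r)=\max_ja_j+O(1)$. The estimates leading to (9) show that (A) holds with $\max(S(x,z),S(z,y))$ in place of the sum. Take $m=0$ and $s(X)=\log X$.

For $t,t'\ge0$ we have $|\max(t,t')-t|\le t'$. So the proofs of Lemmas 8–10 apply. The one difference is that, in Lemma 9, the increments are now bounded in size by the stated values. Steps 1–4 then give (8), and (7) with $\max(\mathsf A,\mathsf B)$ in place of $\mathsf A+\mathsf B$.

Choose $\chi_0$ decreasing from 1 to 0 on $[t+\delta,t+2\delta]$ and constant on either side. Then $\chi(\mathsf A)\chi(\mathsf B)$ lies between the indicators of the events $\max(\mathsf A,\mathsf B)\le(t+\delta)\log X$ and $\max(\mathsf A,\mathsf B)\le(t+2\delta)\log X$. As in Step 5, for $X/R\le|q|,|q'|\le X$,
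$$\mathbb P\big(S(a/q)\le t\log X\big)\le\mathbb P\big(S(a'/q')\le(t+3\delta)\log X\big)+o(1).$$
Averaging over $q'$ gives an upper bound for a fixed denominator, and averaging over $q$ gives a lower bound. Since Hensley's limit is continuous in $t$, letting $\delta\to0$ finishes the proof. ∎

### 4.4 Dedekind sums: Theorem 2(b)

Define $S(\sigma\infty,\sigma r)=\operatorname{Ded}(r)$ for $\sigma\in\mathrm{SL}_2(\mathbb Z)$. For $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with $c\ne0$, put $t(g)=(a+d)/c$. Rademacher's function $t(g)-12\operatorname{Ded}(a/c)$ is additive in $g$ up to an error of at most 3 [RG].

Consider the triple $(\infty,g\infty,gg'\infty)$. Let $c,c',c''$ be the lower left entries of $g,g',gg'$, so that $\rho=|c''/(cc')|$. Direct calculation gives
$$|t(gg')-t(g)-t(g')|=\frac{c^2+c'^2+c''^2}{|cc'c''|}\le\rho+\frac2\rho .$$
This proves (A). ∎

### 4.5 Complex continued fractions: Theorem 3(a)

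Join $x,y\in\mathbb P^1(K)$ by an edge when $\Delta(x,y)=1$, and let $S$ be the graph distance. Paths from $\infty$ to $a/q$ correspond to division chains for $(a,q)$ with arbitrary quotients in $\mathcal O$.

Rolletschek [R] proved that, for $d=1,2,3,7$, choosing a remainder of least norm at every step minimises the number of divisions. (This fails for $d=11$.) So the nearest integer convergents of $y$ form a shortest path from $\infty$ to $y$, and $S(y)=\ell(y)+1$.

To check (A), take $x=\infty$ and $z=p/k$ in lowest terms, so that $\rho^{-1}=|k|^2|y-z|$. Let $P_j/Q_j$ be the convergents of $y$, with $(P_{-1},Q_{-1})=(1,0)$, and put $e_j=|Q_jy-P_j|$. Then $e_{-1}=1$ and $e_j\le\theta e_{j-1}$, where $\theta<1$ is the covering radius of $\mathcal O$. Since $|P_jQ_{j-1}-P_{j-1}Q_j|=1$,
$$|Q_j|e_{j-1}\le1+|Q_{j-1}|e_j\le1+\theta^2|Q_{j-1}|e_{j-2}\qquad(j\ge1).$$
Hence $|Q_j|e_{j-1}\le(1-\theta^2)^{-1}$ for all $j\ge0$.

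Take the first $j\ge0$ with $e_j<1/|k|$. Then $|Q_j|\ll|k|$, and
$$\Delta(z,P_j/Q_j)\le|k|e_j+|Q_j||k||y-z|\ll1+\rho^{-1}.$$
The Euclidean algorithm gives $S\ll\log(2+\Delta)$. Since $P_j/Q_j$ lies on a shortest path from $x$ to $y$,
$$0\le S(x,z)+S(z,y)-S(x,y)\le2S(z,P_j/Q_j)\ll1+\rho^{-1}.$$
This proves (A).

Finally, $\Sigma_N$ is the union of the sets of fractions with denominator $q$, over $|q|^2=N$. The closed fundamental domain used in [KLL] repeats only $O(|q|)$ boundary points for each $q$, which is negligible. ∎

## 5. The variance: proof of Theorem 1(b)

Here $K=\mathbb Q$, and $\delta,\delta_0,\delta_1,\dots$ are small positive constants. For $\sigma\in\mathrm{SL}_2(\mathbb Z)$ write $f_\sigma=f|_2\sigma=\sum_{k\ge1}a_\sigma(k)e^{2\pi ikz/L}$, and put
$$P_\sigma(x,y)=2\pi y\operatorname{Re}f_\sigma(x+iy),\qquad\Psi_\sigma(x,y)=\int_y^\infty P_\sigma(x,t)\,\frac{dt}t .$$
Since $f$ is cuspidal, $\partial_x^jP_\sigma\ll_jy^{-j}e^{-y/L}$. Deligne's bound gives $a_\sigma(k)\ll k^{1/2+o(1)}$.

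We also use effective equidistribution of closed horocycles and decay of matrix coefficients; see [Ve, §9]. Let $\mathrm a(y)=\operatorname{diag}(y^{1/2},y^{-1/2})$. For smooth $\Theta$ of mean zero on $\Gamma(L)\backslash\mathrm{SL}_2(\mathbb R)$ and $0<y\le 1$,
$$\int_0^L\Theta(u(x)\mathrm a(y))\,dx\ll y^{\delta_0}\|\Theta\|,\qquad\langle\Theta(\cdot\,u(t)),\Theta\rangle\ll(1+|t|)^{-\delta_0}\|\Theta\|^2. \tag{10}$$
Here $\|\Theta\|$ is the sup norm of $\Theta$ and its Lie derivatives up to a fixed order.

**Lemma 12.** Let $0<y\le y'$, and let $W(x)$ be either $P_\sigma(x,y)P_\sigma(x,y')$ or $P_\sigma(x,y)$. Its Fourier coefficients on $\mathbb R/L\mathbb Z$ satisfy
$$\widehat W(k)\ll y^{\delta_1}(1+|k|y)^{-2}\qquad(k\ne0).$$

*Proof.* Integration by parts gives $\widehat W(k)\ll(1+|k|y)^{-4}$. So it suffices to prove $\widehat W(k)\ll y^{2\delta_1}$ for $y\le1$.

By Deligne's bound, the coefficients of $P_\sigma(\cdot,y)$ are $\ll y^{1/2-o(1)}$. This settles the second choice of $W$. The coefficients of $P_\sigma(\cdot,y')$ have $\ell^1$ norm $\ll y'^{-1/2}y^{-o(1)}$. So for the product,
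$$\widehat W(k)\ll(y'/y)^{-1/2}y^{-o(1)}. \tag{11}$$

When $y'/y$ is small we use an argument of Venkatesh [Ve, §3]. Let $\tilde P$ be $2\pi$ times the real part of the usual lift of $f_\sigma$ to the group. Then $W(x)=\Theta(u(x)\mathrm a(y))$, where $\Theta(g)=\tilde P(g)\tilde P(g\,\mathrm a(y'/y))$ and $\|\Theta\|\ll(y'/y)^{O(1)}$. Since $k\ne0$, we may subtract the mean of $\Theta$.

We have $u(x+yt)\mathrm a(y)=u(x)\mathrm a(y)u(t)$. So $\widehat W(k)$ is unchanged if $\Theta$ is replaced by
$$\Theta_U(g)=\frac1U\int_0^U\Theta(gu(t))\,e^{-2\pi ikyt/L}\,dt\qquad(U\ge1).$$
Apply Cauchy–Schwarz, and then both parts of (10) to $|\Theta_U|^2$ and its mean. This gives
$$|\widehat W(k)|^2\ll\big(U^{-\delta_0}+y^{\delta_0}U^{O(1)}\big)\|\Theta\|^2 .$$
Taking $U$ to be a small power of $1/y$ gives $\widehat W(k)\ll y^{\delta_2}(y'/y)^{O(1)}$. Use this bound when $y'/y$ is at most a sufficiently small power of $1/y$, and (11) otherwise. ∎

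**Averages over reduced fractions.** For $\gcd(j,q,L)=1$, let $\mathbb E_j$ denote the average over $b$ modulo $Lq$ with $b\equiv j\pmod L$ and $\gcd(b,q)=1$. Detect coprimality by Möbius inversion over the divisors $e\mid q$ prime to $L$. For each $e$, the points $\pm b/q$ with $e\mid b$ and $b\equiv j\pmod L$ are $q/e$ equally spaced points of $\mathbb R/L\mathbb Z$. The sum of $W$ over them is
$$\frac qe\Big(\widehat W(0)+O\Big(\sum_{l\ne0}|\widehat W(lq/e)|\Big)\Big)=\frac qe\widehat W(0)+O(y^{\delta_1-1}).$$
Hence
$$\mathbb E_jW(\pm b/q)=\widehat W(0)+O(q^{-1+o(1)}y^{\delta_1-1}).$$

Put $\varepsilon=\delta_1/2$ and $y_\pm=q^{-1\pm\varepsilon}$. Integrate the last estimate over heights at least $y_-$; heights above $q$ are negligible. By Parseval, for $y,y'\in\{y_-,y_+\}$,
$$\mathbb E_j\Psi_\sigma(\pm b/q,y)\ll q^{-\delta},\qquad\mathbb E_j\,\Psi_\sigma(\pm b/q,y)\Psi_\sigma(\pm b/q,y')=V_\sigma\Big(\frac{y+y'}2\Big)+O(q^{-\delta}), \tag{12}$$
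where
$$V_\sigma(y)=\frac12\sum_{k\ge1}(L/k)^2|a_\sigma(k)|^2e^{-4\pi ky/L}.$$
By (10),
$$V_\sigma''(y)=\frac{8\pi^2}L\int_0^L|f_\sigma(x+iy)|^2dx=\frac{C_f}{2y^2}+O(y^{\delta_0-2}).$$
Integrating twice gives, for $y\le1$,
$$V_\sigma(y)=\tfrac12C_f\log(1/y)+\nu_\sigma+O(y^{\delta_0}). \tag{13}$$
The constant $\nu_\sigma$ depends only on the $\Gamma_0(L)$-class of the cusp $\sigma\infty$.

**Splitting the symbol.** We have $\langle a/q\rangle=\int_0^\infty P_1(a/q,y)\,dy/y$. Write this as $A+M+B$, according to the ranges $y>y_+$, $y_-\le y\le y_+$ and $y<y_-$. With $g$ and $b$ as in §3.3, modularity gives $P_1(a/q,y)=-P_g(-b/q,1/(q^2y))$. Therefore
$$A=\Psi_1(a/q,y_+),\quad A+M=\Psi_1(a/q,y_-),\quad B=-\Psi_g(-b/q,y_+),\quad M+B=-\Psi_g(-b/q,y_-).$$
The function $\Psi_g$ depends only on $(q,b)$ modulo $L$. So (12) applies after conditioning on $a$ or $b$ modulo $L$. In particular, the mean of $\langle a/q\rangle$ is $O(q^{-\delta})$.

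For the second moment we use the identity
$$(A+M+B)^2=(A+M)^2+(M+B)^2-M^2+2AB .$$
By (12) and (13), up to errors $O(q^{-\delta})$,
$$\begin{aligned}\mathbb E(A+M)^2&=\tfrac12C_f(1+\varepsilon)\log q+\nu_1,\\ \mathbb E(M+B)^2&=\tfrac12C_f(1+\varepsilon)\log q+\mathbb E\,\nu_g,\\ \mathbb E M^2&=C_f(\varepsilon\log q-\log2).\end{aligned}$$

For the cross term, put $F(x)=\Psi_1(x/q,y_+)$ and $F'(x)=\Psi_{[q,x]}(-x/q,y_+)$, with the conventions of Step 3. These are functions modulo $q$ of size $O(\log q)$. We have $\partial_x\Psi_\sigma(x,y_+)\ll1/y_+$, and $\Psi_1(\cdot,y_+)$ has integral zero. So $F$ has mean $O(q^{-\varepsilon})$. Also, for $0\le h<H=\lceil q^{\varepsilon/2}\rceil$, shifting the argument of $F$ by $h$, or that of $F'$ by $Lh$, changes the value by $O(q^{-\varepsilon/2})$. Theorem 5 now gives $\mathbb E\,AB\ll q^{-\delta}$. Altogether,
$$\mathbb E\langle a/q\rangle^2=C_f\log q+C_f\log2+\nu_1+\mathbb E\,\nu_g+O(q^{-\delta}).$$

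Finally, let $d=\gcd(q,L)$. The $\Gamma_0(L)$-class of $a/q$ is determined by $d$ and by the unit $a\cdot(q/d)$ modulo $\gcd(d,L/d)$. This unit is uniformly distributed. So $\mathbb E\,\nu_g$ depends only on $d$, and we may take $D_{f,d}=C_f\log2+\nu_1+\mathbb E\,\nu_g$. ∎
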